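# Branch points of the two-phase membrane problem: sharp regularity, asymptotics and unique continuation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\Delta u=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}}$ in any dimension $n\ge2$. Near branch points the normals of the two free boundaries have modulus of continuity $1/|\log r|$, and this is optimal. At a branch point the free boundaries either coincide locally, or separate at the rate $|x|/|\log|x||$ with an explicit universal constant, or have a polynomial leading term. Infinite-order contact is otherwise impossible. Apart from analytic hypersurfaces, the branch set has locally finite $\mathcal H^{n-2}$ measure.

## 1. Results

Let $\lambda_\pm>0$ be constants and let $u$ solve
$$\Delta u=\lambda_+\chi_{\{u>0\}}-\lambda_-\chi_{\{u<0\}}\quad\text{in }\Omega\subset\mathbb R^n .$$
Put $\Gamma_\pm=\Omega\cap\partial\{\pm u>0\}$. The set of *branch points* is $\mathcal B=\Gamma_+\cap\Gamma_-\cap\{\nabla u=0\}$.

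**Previous results.** Shahgholian and Weiss [SW] proved that for $n=2$ the sets $\Gamma_\pm$ are $C^1$ graphs near a branch point. They also proved that $\Gamma_\pm$ have locally finite $\mathcal H^{n-1}$ measure in every dimension. Shahgholian, Uraltseva and Weiss [SUW] extended the $C^1$ theorem to all $n$ and to Lipschitz coefficients, and showed by an example that $C^{1,\mathrm{Dini}}$ regularity can fail; see also [PSU]. To my knowledge these are the best results for this equation. They do not give the optimal modulus, the rate of separation, or the structure of $\mathcal B$.

There are related results for other equations. Savin and Yu [SY] proved optimal $C^{1,\log}$ regularity in the triple membrane problem. For the two-phase Bernoulli problem, Ferreri, Spolaor and Velichkov proved that branching points are locally finite in the plane [FSV2]. In higher dimensions they proved a dimension bound under an analytic separation assumption [FSV1].

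**The signed gap.** Write $X=(x,x_n)$ with $x\in\mathbb R^{n-1}$, and $t^\pm=\max(\pm t,0)$. By [SUW], at a branch point there are *adapted coordinates* in which, locally,
$$\{\pm u>0\}=\{\pm(x_n-g_\pm(x))>0\},\qquad g_-\le g_+,\quad g_\pm\in C^1,\tag{1.1}$$
with $g_\pm(0)=0$ and $\nabla g_\pm(0)=0$. Set
$$\mu=\frac1{\lambda_+}+\frac1{\lambda_-},\qquad \gamma_\pm=\frac1{\mu\lambda_\pm},\qquad S=\gamma_+^2+\gamma_-^2,$$
$$\beta(x)=|\nabla u(x,g_+(x))|\sqrt{1+|\nabla g_+(x)|^2},\qquad h=g_+-g_--\mu\beta .$$
Since $\beta=0$ where $g_+>g_-$, we have $h^+=g_+-g_-$ and $h^-=\mu\beta$. The zeros of the continuous function $h$ correspond exactly to branch points.

**Theorem A (sharp modulus).** Near every branch point,
$$|\nabla g_\pm(x)-\nabla g_\pm(y)|\le \frac{C}{|\log|x-y||}.$$
The same neighbourhood, coordinates and constant work for all solutions uniformly close enough to $u$. For every $n\ge2$ and all $\lambda_\pm$, there is a solution for which the right side cannot be replaced by $o(1/|\log|x-y||)$.

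**Theorem B (classification).** At a branch point, in adapted coordinates, exactly one of the following holds.

1. $h\equiv0$ near $0$. Then locally $\Gamma_+=\Gamma_-=\mathcal B$, and this set is an analytic hypersurface.
2. (*Logarithmic point.*) There is a unit vector $e\in\mathbb R^{n-1}$ such that, up to errors $o(|x|/|\log|x||)$,
$$h(x)=\frac\pi S\,\frac{e\cdot x}{|\log|x||},\qquad g_\pm(x)=\pm\frac{\pi}{S}\,\frac{S^{-1}\gamma_\pm^2\,e\cdot x+\gamma_\pm(e\cdot x)^-}{|\log|x||}.$$
3. There are $\alpha>0$ and a nonzero homogeneous polynomial $Q$ of degree $k\ge2$ with $h=Q+O(|x|^{k+\alpha})$. Moreover $g_\pm=O(|x|^2)$.

For $\lambda_+=\lambda_-$, case 2 reads $g_\pm(x)\approx\pm\pi(e\cdot x)^+/|\log|x||$.

**Theorem C (the branch set).** Let $\mathcal B^*$ be the set of branch points in cases 2 and 3.

* $\mathcal B^*$ is open and closed in $\mathcal B$.
* $\mathcal B^*$ is countably $(n-2)$-rectifiable and has locally finite $\mathcal H^{n-2}$ measure. In particular it is locally finite when $n=2$.
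* The logarithmic points form a relatively open subset of $\mathcal B$, which is an $(n-2)$-dimensional $C^1$ manifold.

**Method.** In each ball we replace the two phases by solutions of the classical obstacle problem. The error is quadratic in $h$. Its leading term drives the logarithmic behaviour; this mechanism is in the spirit of [SY] and of the tracking of quadratic projections in [ASW]. For unique continuation we show that the replacements are analytic with almost full radius, and then prove a discrete Carleman-type estimate.

## 2. Preliminaries

Balls in $\mathbb R^n$ and $\mathbb R^{n-1}$ are written $B_r$ and $B'_r$, and $B_r^+=B_r\cap\{x_n>0\}$. Put
$$U_0(t)=\tfrac12(t^+)^2,\qquad U(t)=\lambda_+U_0(t)-\lambda_-U_0(-t),\qquad u_\pm=u^\pm/\lambda_\pm .$$
An *obstacle solution* is a function $w\ge0$ with $\Delta w=\chi_{\{w>0\}}$. We use the following known results.

* **(K1)** [U] Solutions satisfy interior $C^{1,1}$ estimates.
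* **(K2)** [SUW, PSU] Suppose $|u|\le M$ in $B_1$ and $u(0)=0$. If $|\nabla u(0)|$ and the distances from $0$ to both phases are small enough, then $\Gamma_\pm\cap B_{r_0}$ are $C^1$ graphs in a common direction. The smallness, $r_0$ and the modulus of continuity of the normals depend only on $n,\lambda_\pm,M$.
* **(K3)** [SUW, PSU] There is $c_0(n,\lambda_\pm)>0$ such that, for any vector $\xi$, the inequality $\partial_\xi u-|u|\ge-c_0$ in $B_{1/2}$ implies $\partial_\xi u-|u|\ge0$ in $B_{1/4}$.
* **(K4)** [C, KN, PSU] Fix $R<1$. If an obstacle solution $w$ is uniformly close enough to $U_0(x_n)$ in $B_1$, then $\{w>0\}=\{x_n>f(x)\}$ in $B_R$ with $f$ analytic. There $f$ and $w|_{\{w>0\}}$ have uniform $C^k$ bounds for every $k$.

We also use two standard consequences of the maximum principle. If $u,\tilde u$ are solutions, then $(u-\tilde u)^+$ is subharmonic. If $X\in\Gamma_\pm$, then $\sup_{B_r(X)}u_\pm\ge r^2/(2n)$ (nondegeneracy).

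Fix $M$. Constants may depend on $n,\lambda_\pm,M$. Let $\mathcal F(\theta)$ be the class of solutions in $B_2'\times(-2,2)$ that satisfy (1.1) and
$$g_+(0)=0,\qquad |\nabla^2u|\le M,\qquad |u-U(x_n)|,\ |g_\pm|,\ |\nabla g_\pm|,\ |h|\le\theta .$$
A centre $x$ is always lifted to $X=(x,g_+(x))$. Define
$$u_{x,r}(Y)=r^{-2}u(X+rY),\qquad m(x,r)=\sup_{B'_r(x)}|h|,\qquad \varepsilon(x,r)=m(x,r)/r .$$
The functions $g_\pm$ and $h$ scale like lengths. Also
$$|h(x)|\asymp\operatorname{dist}(X,\Gamma_-)+|\nabla u(X)|,\tag{2.1}$$
so the size of $h$ is unaffected, up to constants, by small rotations of the coordinates.

**Lemma 1.** For every $\theta>0$ there is $\eta\in(0,\theta]$ such that $u_{x,r}\in\mathcal F(\theta)$ whenever
$$u\in\mathcal F(\eta),\qquad |x|\le1,\qquad r\le\tfrac14,\qquad |h(x)|\le\eta r .$$
At a branch point in adapted coordinates, with $M$ a local bound for $|\nabla^2u|$, we have $u_{0,r}\in\mathcal F(\theta)$ for all small $r$.

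*Proof.* Consider a sequence with $\eta\to0$. The claim is clear if $r$ stays away from $0$. If $r\to0$, the rescaled graphs tend to $0$ in $C^1_{\rm loc}$. A subsequence of the rescaled solutions converges in $C^1_{\rm loc}$ to a function $u_\infty$ with bounded Hessian and $\nabla u_\infty(0)=0$.

The function $u_\infty-U(x_n)$ is harmonic and vanishes on $\{x_n=0\}$, so it equals $x_n\,b\cdot x$ for some $b$. Since $x_nu_\infty\ge0$, we get $b=0$. The $C^1$ convergence then gives $h\to0$ for the rescalings. The last assertion has the same proof. ∎

By (K1), (K2) and nondegeneracy, solutions uniformly close to $u$ near a branch point also belong to $\mathcal F(\eta)$, after a small vertical translation and one fixed rescaling. It therefore suffices to work in $\mathcal F(\eta)$.

**Lemma 2.** Let $u$ satisfy (1.1), $|\nabla^2u|\le M$ and $|u-U(\nu\cdot X)|\le a$ in $B_1$, where $|\nu|=1$. Then the upward unit normals of $\Gamma_\pm\cap B_{1/4}$ are within $Ca$ of $\nu$.

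*Proof.* We may assume $a>0$ is small. By interpolation, $\partial_\nu u-|u|\ge-C\sqrt a$ in $B_{1/2}$.

Let $\tau\perp\nu$ be a unit vector. Caccioppoli's inequality for the subharmonic function $|u-U(\nu\cdot X)|$ gives $\|\partial_\tau u\|_{L^2(B_{3/4})}\le Ca$. The function $|\partial_\tau u|$ is subharmonic, as a limit of absolute difference quotients. Hence $|\partial_\tau u|\le Ca$ in $B_{1/2}$.

For a large constant $K$, (K3) applies to $\xi=\nu\pm\tau/(Ka)$. Each upward normal $N$ therefore satisfies $N\cdot\xi\ge0$, which is the claim. ∎

## 3. Flat obstacle solutions

**Lemma 3.** Let $0<\delta\le1/4$, and let $\theta$ be small depending on $\delta$. Let $w,\tilde w$ be obstacle solutions in $B_1$, both within $\theta$ of $U_0(x_n)$, with graphs $f,\tilde f$. Suppose $|w-\tilde w|\le d$ in $B_1$. Then, with constants depending on $\delta$ and $k$:

**(a)** $\|f-\tilde f\|_{C^k(B'_{1-\delta})}\le Cd$, and
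$$\|f\|_{C^k(B'_{1-\delta})}+\|w-x_n^2/2\|_{C^k(B_{1-\delta}\cap\{w>0\})}\le C\theta .$$

**(b)** There is a harmonic function $\psi$, odd in $x_n$, such that
$$|w-\tilde w+\psi(x,x_n^+)|\le C\theta d\ \text{ in }B_{1/2},\qquad |\nabla(f-\tilde f)(0)-\nabla_x\partial_n\psi(0)|\le C\theta d .$$

**(c)** For each unit $\omega\in\mathbb R^{n-1}$, the functions $t\mapsto f(t\omega)$ and $t\mapsto\tilde f(t\omega)$ extend holomorphically to $|t|<1-\delta$. There $|f|\le C\theta$ and $|f-\tilde f|\le Cd$.

*Proof.* (a) We use the partial Legendre transform of [KN]. By (K4) and interpolation, $X\mapsto(x,\partial_nw)$ is a diffeomorphism close to the identity on $\overline{\{w>0\}}\cap B_{1-\delta/8}$. Its image contains $B^+_{1-\delta/6}$. On this half-ball define
$$v(x,y_n)=\max_{x_n}\big(x_ny_n-w(x,x_n)\big)-\tfrac12y_n^2 ,$$
the maximum being over $(x,x_n)\in B_{1-\delta/8}$. The equation $\Delta w=1$ becomes
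$$\Delta v=\mathcal N(\nabla^2v):=|\nabla_x\partial_nv|^2-\partial_n^2v\,\Delta_xv,\qquad v(x,0)=0,\qquad \partial_nv(x,0)=f(x).$$
The function $v$ is bounded in every $C^k$ and small in $C^3$. Its definition gives $|v-\tilde v|\le d$. The difference solves a linear elliptic equation and vanishes on the flat boundary, so
$$\|v-\tilde v\|_{C^k(B^+_{1-\delta/4})}\le Cd .$$
Taking $\tilde w=U_0(x_n)$ gives $\|v\|_{C^k}\le C\theta$. Inverting the transform proves (a).

(b) Fix a smooth domain $\mathcal O$ with $B^+_{1-\delta/2}\subset\mathcal O\subset B^+_{1-\delta/4}$. Let $\psi$ be the harmonic replacement of $v-\tilde v$ in $\mathcal O$, reflected oddly. Since $\mathcal N$ is quadratic, $\|v-\tilde v-\psi\|_{C^2(\mathcal O)}\le C\theta d$.

By Legendre duality, $(w-\tilde w)(X)$ lies between the values of $\tilde v-v$ at $(x,\partial_nw(X))$ and at $(x,\partial_n\tilde w(X))$. Both points equal $(x,x_n^+)+O(\theta)$. This proves (b).

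(c) We combine complex scaling (cf. [SZ]) with the parameter trick of [A]. Take a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1-\delta]$ and $\chi=0$ on $[1-2\delta/3,\infty)$. Put
$$\Phi_\zeta(Y)=e^{\zeta\chi(|Y|)}Y,\qquad \zeta\in\mathcal R=\{-2\le\operatorname{Re}\zeta\le0,\ |\operatorname{Im}\zeta|\le2\pi\}.$$
With $r=|Y|$, the number $b=1+\zeta r\chi'(r)$ has real part at least $1$. So the Jacobian matrix $D\Phi_\zeta$ is invertible. Set $\nabla^\zeta=(D\Phi_\zeta)^{-T}\nabla$ and $L_\zeta=\nabla^\zeta\cdot\nabla^\zeta$. In polar coordinates,
$$L_\zeta=\partial_z^2+\frac{n-1}z\partial_z+\frac1{z^2}\Delta_{\mathbb S^{n-1}},\qquad z=re^{\zeta\chi(r)},\quad \partial_z=(be^{\zeta\chi})^{-1}\partial_r .$$
Multiplied by $be^{2\zeta\chi}$, its principal symbol is $b^{-1}\xi_r^2+b|\xi_{\rm tan}|^2$, which has positive real part. Hence the Dirichlet Schauder estimates [ADN] apply.

The Dirichlet problem for $L_\zeta$ in $\mathcal O$ has trivial kernel. Indeed, expand a kernel element in odd spherical harmonics in $B^+_{1-\delta/2}$. Each coefficient of degree $k$ is a bounded solution of the radial equation, hence a multiple of $z^k$. On the annulus where $\chi=0$, the function therefore agrees with an odd harmonic function defined in the whole ball. Gluing the two gives a harmonic function in $\mathcal O$ with zero boundary values. It vanishes, so all the coefficients vanish, and so does the kernel element.

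By the method of continuity, the Dirichlet problem for $L_\zeta$ is uniquely solvable in $C^{2,1/2}(\overline{\mathcal O};\mathbb C)$, uniformly for $\zeta\in\mathcal R$. For small $\theta$, the contraction principle gives a unique small solution of
$$L_\zeta v^\zeta=\mathcal N(\nabla^\zeta\nabla^\zeta v^\zeta)\ \text{ in }\mathcal O,\qquad v^\zeta=v\ \text{ on }\partial\mathcal O .$$
It is holomorphic in $\zeta$, and $\|v^\zeta-\tilde v^\zeta\|_{C^{2,1/2}}\le Cd$. For real $\zeta$, uniqueness gives $v^\zeta=v\circ\Phi_\zeta$. Thus, for $|x|\le1-\delta$, the function $e^{-\zeta}\partial_nv^\zeta(x,0)$ extends $\zeta\mapsto f(e^\zeta x)$ to $\mathcal R$.

The same argument applies to $s^{-2}(v(sY)-sf(0)y_n)$ for $0<s\le1$. So $f(e^\zeta x)$ extends to the half-strip $\operatorname{Re}\zeta<0$, $|\operatorname{Im}\zeta|<2\pi$. Since $f$ is analytic at $0$, the extension is a power series in $e^\zeta$ when $\operatorname{Re}\zeta\ll0$. It is therefore $2\pi i$-periodic and defines a holomorphic function of $e^\zeta$ in the unit disc. The bounds on $\mathcal R$ and the maximum principle give (c). ∎

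## 4. Decoupling the phases

Put $G_\pm=g_\pm\mp\beta/\lambda_\pm$. Then
$$h=G_+-G_-,\qquad g_\pm=G_\pm\pm\gamma_\pm h^- .\tag{4.1}$$
From now on $\sigma=1/12$.

**Lemma 4.** Let $0<\delta\le1/4$, and let $u\in\mathcal F(\theta)$ with $\theta$ small depending on $\delta$. Put $\varepsilon=\varepsilon(0,1)$. Let $w_\pm$ be the obstacle solutions in $B_1$ with boundary values $u_\pm$. Then:

**(i)** $0\le w_\pm-u_\pm\le C\varepsilon^2$ in $B_1$.

**(ii)** The free boundaries $x_n=f_\pm(x)$ of $w_\pm$ satisfy $|f_\pm-G_\pm|\le C_\delta\varepsilon^{1+\sigma}$ in $B'_{1-\delta}$.

*Proof.* Integration by parts gives
$$\Delta u_\pm=\chi_{\{u_\pm>0\}}+\lambda_\pm^{-1}\beta(x)\,\delta_{\{x_n=g_\pm(x)\}},\tag{4.2}$$
where the last measure is integrated with respect to $dx$. If $\varepsilon=0$, then $w_\pm=u_\pm$. So assume $\varepsilon>0$.

(i) We treat $w_+$. On $\{u_+>w_+\}$ we have $\Delta u_+=1\ge\Delta w_+$. Hence $u_+\le w_+$.

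Next we show that
$$|\nabla u|^2\le C_0(\varepsilon^2+|u|)\quad\text{in }B_1 .$$
This is clear on $\{u=0\}$. Otherwise let $s$ be the vertical distance from $X$ to the boundary of its phase. If $|u(X)|\ge s^2$, use $|\nabla u(X)|\le C\varepsilon+Ms$. If $|u(X)|<s^2$, then $u$ has one sign in the ball of radius $\sqrt{|u(X)|}/2$ about $X$, and Taylor's formula gives $|\nabla u(X)|\le C\sqrt{|u(X)|}$.

Let $c=\lambda_+/C_0$, and define $A$ by $c\log(1+A)=1$. Let $\phi\in C^{1,1}(\mathbb R)$ satisfy
$$\phi=0\ \text{ on }(-\infty,-A\varepsilon^2],\qquad \phi''(s)=\frac c{\varepsilon^2+|s|}\ \text{ on }(-A\varepsilon^2,0),\qquad \phi'=1\ \text{ on }[0,\infty).$$
Then $s^+\le\phi(s)\le s^++A\varepsilon^2$, and almost everywhere
$$\Delta\phi(u)=\phi'(u)\Delta u+\phi''(u)|\nabla u|^2\le\lambda_+ .$$
The maximum principle on $\{w_+>\phi(u)/\lambda_+\}$ gives $w_+\le\phi(u)/\lambda_+$. This proves (i).

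(ii) Lemma 3 applies to $w_+$, and to $w_-$ after reflection. Since $\partial_n^2w_\pm\ge1/2$ where $w_\pm>0$, part (i) gives $|f_\pm-g_\pm|\le C\varepsilon$ in $B'_{1-\delta/2}$. Thus $|f_+-f_-|\le C\varepsilon$ there.

Fix $x\in B'_{1-\delta}$. By interpolation, $|\nabla f_+(x)-\nabla f_-(x)|\le C\varepsilon^{1/2}$. Let $\nu$ be the upward unit normal of the graph of $f_+$ at $x$. Use coordinates $X+y+t\nu$ with $y\perp\nu$. Put
$$t_\pm=\nu_n\big(f_\pm(x)-g_+(x)\big),\qquad b=(t_--t_+)^+/\mu,\qquad a_\pm=t_\pm\pm b/\lambda_\pm .$$
All these numbers are $O(\varepsilon)$. The function
$$u_*(t)=b(t-a_+)+\lambda_+U_0(t-a_+)-\lambda_-U_0(a_--t)$$
is a nondecreasing one-dimensional solution. It differs from $\lambda_+U_0(t-t_+)-\lambda_-U_0(t_--t)$ by $O(\varepsilon^2)$.

Let $\ell=\varepsilon^{2/3}$, $d=\varepsilon^{5/6}$ and $s=\varepsilon^{7/6}$. In the cylinder $\{|y|\le\ell,\ |t|\le d\}$, the graph of $f_\pm$ is within $C(\ell^2+\ell\varepsilon^{1/2})\le Cs$ of $\{t=t_\pm\}$. Also $\sqrt{2w_\pm}=(1+O(d))\operatorname{dist}(\cdot,\{w_\pm=0\})$ there. By (i), in the cylinder,
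$$u_*(t-Cs)-C\varepsilon^2\le u\le u_*(t+Cs)+C\varepsilon^2 .$$
Near $t=\pm d$ we have $u_*'\ge cd$, and $sd=\varepsilon^2$. So for large $C_1$ the subharmonic functions
$$(u-u_*(t+C_1s))^+\qquad\text{and}\qquad(u_*(t-C_1s)-u)^+$$
vanish on $\{t=\pm d\}$. They are at most $C\varepsilon^2$, so they lie below the harmonic function
$$C\varepsilon^2\ell^{-2}\big(|y|^2+(n-1)(d^2-t^2)\big).$$
Put $\tau=\varepsilon^{1+\sigma}$, so that $\tau^2=\varepsilon s$. In any ball $B_{C\varepsilon}(X)$ we obtain
$$|u-u_*|\le C\tau^2,\qquad |\nabla u-u_*'\nu|\le C\tau ,$$
the second estimate by interpolation.

If $a_+<0$, then $u(X)=0$ gives $a_+^2\le C\tau^2$. If $a_+>0$, nondegeneracy in $B_{a_+}(X)$ gives the same bound. Arguing likewise at $(x,g_-(x))$, we find
$$a_+=O(\tau),\qquad a_-=\nu_n(g_--g_+)(x)+O(\tau),\qquad \nabla u(X)=b\nu+O(\tau).$$
Now $\beta(x)$ is the value at $\nabla u(X)$ of $\xi\mapsto|\xi|^2/\xi_n$. This map, extended by $0$ at the origin, is Lipschitz on the cone $\{|\xi|\le2\xi_n\}$. Hence $\beta(x)=b/\nu_n+O(\tau)$. Substituting the definitions of $a_\pm$ gives (ii). ∎

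**Remark.** The proof of (ii) uses only (i), flatness, and the bound $|h|\le C\varepsilon$ in $B'_{1-\delta/2}$. By (2.1), part (ii) therefore holds with the same $\varepsilon$ after a small rotation about the origin.

Fix $\theta_0$ small, let $\eta=\eta(\theta_0)$ be given by Lemma 1, and let $u\in\mathcal F(\eta)$. Call $(x,r)$ *admissible* if $|x|\le1$, $r\le1/4$ and $|h(x)|\le\eta r$. For such a pair, let $w_\pm^{x,r}$ be the replacements in $B_r(X)$, let $f_\pm^{x,r}$ be their graphs, and put $H^{x,r}=f_+^{x,r}-f_-^{x,r}$. Lemma 4 gives
$$|G_\pm-f_\pm^{x,r}|+|h-H^{x,r}|\le Cr\,\varepsilon(x,r)^{1+\sigma}\quad\text{in }B'_{3r/4}(x).\tag{4.3}$$
Suppose $(y,s)$ is also admissible, $B_s(Y)\subset B_r(X)$, and $s/r$ is bounded below by a fixed constant. Then Lemmas 4(i) and 3(a) give
$$|\nabla^j(f_\pm^{x,r}-f_\pm^{y,s})|\le C_jr^{1-j}\varepsilon(x,r)^2\quad\text{in }B'_{3s/4}(y).\tag{4.4}$$

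## 5. The logarithmic drift

Fix the centre $x$ and omit it from the notation. For admissible $r$, let $\nu_\pm(r)$ be the upward unit normal of the graph of $f^r_\pm$ at its point nearest to $X$. Define
$$p(r)=\nu_-(r)-\nu_+(r),\qquad \kappa(r)=r\max_\pm\sup_{B_{r/2}(X)\cap\{w^r_\pm>0\}}|\nabla^3w^r_\pm|,$$
$$E(r)=\kappa(r)+\varepsilon(r)^{1+\sigma}+|h(x)|/r .$$
All these quantities are $O(\theta_0)$.

Choose $0\le\varphi\in C_c^\infty((0,1/4))$ with $\int_{\{y_n>0\}}y_1^2y_n^2\,\varphi(|Y|)\,dY=1$. Set
$$I_r(W;\nu)=r^{-n-4}\int W(X+Y)\,\big(Y-(Y\cdot\nu)\nu\big)(Y\cdot\nu)\,\varphi(|Y|/r)\,dY,$$
$$\hat\nu_\pm(r)=\nu_\pm(r)-I_r\big(w^r_\pm-u_\pm;\nu_+(r)\big),\qquad \hat p=\hat\nu_--\hat\nu_+ .$$
By Lemma 4(i), $\hat\nu_\pm=\nu_\pm+O(\varepsilon^2)$.

**Lemma 5.** There is $\rho\in(0,1/8]$ such that the following holds for small $\theta_0$. Evaluate $\varepsilon,\kappa,p,E,\nu_+$ at an admissible $r$. Then
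$$|p|\le C(\varepsilon+\kappa),\qquad |u(X+Y)-U(\nu_+\cdot Y)|\le C(\varepsilon+\kappa)r^2\quad\text{for }|Y|\le r/4.\tag{5.1}$$
If $\rho r$ is also admissible, then
$$\kappa(\rho r)\le\tfrac12\kappa+C\varepsilon^2,\qquad \varepsilon(\rho r)\le C(|p|+E),\tag{5.2}$$
$$\hat\nu_\pm(\rho r)-\hat\nu_\pm(r)=\pm\frac{\gamma_\pm^2}{\pi}\log\frac1\rho\;|p|\,p+O\big((\varepsilon+|p|)E\big).\tag{5.3}$$

*Proof.* Rescale so that $X=0$ and $r=1$. Let $Y_\pm=O(\varepsilon)$ be the nearest points.

On the free boundary of $w_\pm$ we have $\nabla^2w_\pm=N\otimes N$, where $N$ is the normal. Hence $|\nabla^2f_\pm|\le C\kappa$ in $B'_{1/3}$, and
$$|w_\pm(Y)-U_0(\pm\nu_\pm\cdot(Y-Y_\pm))|\le C\kappa|Y-Y_\pm|^3\quad\text{in }B_{1/3}.$$
Since $|H|\le C\varepsilon$, interpolation gives $|\nabla H(0)|\le C(\varepsilon+\kappa)$. This proves (5.1).

In $B_\rho$, the function $w_\pm^\rho$ is within $C(\kappa\rho^3+\varepsilon^2)$ of the half-space solution above. Lemma 3(a), applied in $B_{9\rho/10}(Y_\pm)$, gives $\kappa(\rho)\le C(\rho\kappa+\rho^{-2}\varepsilon^2)$ with $C$ independent of $\rho$. Fix $\rho$ with $C\rho\le1/2$. The second inequality in (5.2) follows from (4.3) and Taylor's formula for $H$.

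For (5.3), rotate so that $\nu_+(1)=e_n$, and use the Remark after Lemma 4. Write $\theta=\varepsilon+\kappa$ and $I_s(W)=I_s(W;e_n)$. In these coordinates $\|f_\pm\|_{C^2(B'_{1/4})}\le C\theta$, $p_n=O(|p|^2)$, and
$$h(y)=p\cdot(y,0)+O(E)\quad\text{in }B'_{1/4}.\tag{5.4}$$

Consider the positive phase. Let $w,f$ belong to the radius $1$, let $\tilde w,\tilde f$ belong to the radius $\rho$, and put $W=w-u_+$. Evaluating the normals above $0$ instead of at the nearest points changes them by $O(\varepsilon E)$. By (4.4), Lemma 3(b) in $B_\rho$, and orthogonality of spherical harmonics,
$$\nu_+(\rho)-\nu_+(1)=\big(\nabla(f-\tilde f)(0),0\big)+O(\varepsilon E)=-I_\rho(w-\tilde w)+O(\varepsilon E).$$
Here we used $\theta\varepsilon^2\le C\varepsilon E$. Replacing $\nu_+(\rho)$ by $e_n$ in $I_\rho$ costs $O(\varepsilon^4)$. Therefore
$$\hat\nu_+(\rho)-\hat\nu_+(1)=I_1(W)-I_\rho(W)+O(\varepsilon E).\tag{5.5}$$

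Let $\Phi(s)=\int_0^s\varphi(t)t^{n+3}\,dt$. Define $\xi\le0$ by
$$s^{n+3}\xi'(s)=\Phi(s/\rho)-\Phi(s),\qquad \xi=0\ \text{ for }s\ge\tfrac14 .$$
It is constant near $0$, and
$$\Delta\big(y\,y_n\,\xi(|Y|)\big)=y\,y_n\big(\rho^{-n-4}\varphi(|Y|/\rho)-\varphi(|Y|)\big).$$
Test $\Delta W$ against $y\,(y_n-f(y))\,\xi(|Y|)$, using (4.2). With $b=g_+-f=\beta/\lambda_++O(\varepsilon^{1+\sigma})$, this gives
$$\begin{aligned}I_\rho(W)-I_1(W)&=\int y\,\xi(|y|)\Big(\frac{b^2}2-\frac{b\beta}{\lambda_+}\Big)dy+O(\theta\varepsilon^2)\\&=-\frac{\gamma_+^2}2\int y\,\xi(|y|)\,(h^-)^2\,dy+O(\varepsilon E).\end{aligned}\tag{5.6}$$
By (5.4) and symmetry, the last integral equals
$$\tfrac12|p|\,p\int_{\mathbb R^{n-1}}|y_1|^3\,|\xi(|y|)|\,dy+O\big((\varepsilon+|p|)E\big).$$

It remains to compute the constant. Integration by parts and the normalization of $\varphi$ give
$$\int_0^\infty|\xi|\,s^{n+1}ds=\frac{\Phi(\infty)}{n+2}\log\frac1\rho,\qquad \Phi(\infty)=\frac{2n(n+2)}{|\mathbb S^{n-1}|}.$$
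Also $\int_{\mathbb S^{n-2}}|\omega_1|^3=2|\mathbb S^{n-1}|/(\pi n)$. Hence $\int|y_1|^3|\xi|\,dy=\frac4\pi\log\frac1\rho$.

With (5.5) and (5.6), this proves (5.3) for the positive phase. For the negative phase, reflect in $\{y_n=0\}$. This preserves $\beta$ and reverses the signs of $\nabla f$ and $I_s$. ∎

**Lemma 6.** If $|x|\le1$, $r>0$ and $|h(x)|^{1/2}\le r\le\eta$, then
$$\varepsilon(r)+\kappa(r)+|p(r)|\le\frac C{|\log r|},\qquad E(r)\le\frac C{|\log r|^{1+\sigma}}.\tag{5.7}$$
At a branch point in adapted coordinates, either case 2 of Theorem B holds, or $m(0,r)=O(r^{1+\alpha})$ for some $\alpha>0$.

*Proof.* Let $r_j=\rho^jr_0$ with $r_0\in(\rho\eta,\eta]$ arbitrary. Consider the indices with $r_j^2\ge|h(x)|$, and use subscripts for values at $r_j$. Put $P_j=|\hat p_j|$.

By (5.2), the quantity $E_j'=\kappa_j+\varepsilon_j^{1+\sigma}+r_j\ge E(r_j)$ satisfies $E'_{j+1}\le\frac34E'_j+C_1P_j^{1+\sigma}$. Define a majorant by
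$$E_0=E_0'+\varepsilon_0,\qquad E_{j+1}=\tfrac34E_j+C_1P_j^{1+\sigma}.\tag{5.8}$$
We have $E_j\le\frac43E_{j+1}$, and (5.3) gives $P_j\le2P_{j+1}+CE_j$. So (5.2) implies $\varepsilon_j\le C(P_j+E_j)$. With $a=\frac S\pi\log\frac1\rho$, formula (5.3) now yields
$$|\hat p_{j+1}-(1-aP_j)\hat p_j|\le C_2(P_j+E_j)E_j .\tag{5.9}$$

Let $K=1+4C_2/a$ and $T_j=\max(P_j,KE_j)$. For small $\theta_0$, (5.8) and (5.9) give
$$T_{j+1}\le T_j-\tfrac a2T_j^2 .$$
Thus $T_j\le C/(j+1)$. Then (5.8) gives $E_j\le C(j+1)^{-1-\sigma}$. This proves (5.7).

Now let the centre be a branch point in adapted coordinates, so that all $j$ are allowed. If $P_j<KE_j$ for every $j$, then $E_{j+1}\le\frac78E_j$. In that case $m(0,r)=O(r^{1+\alpha})$.

Otherwise $E_j/P_j\le1/K$ for some $j$. For such an index, $P_{j+1}\ge(1-2aP_j)P_j$, and hence
$$\frac{E_{j+1}}{P_{j+1}}\le\frac78\,\frac{E_j}{P_j}+CP_j^\sigma\le\frac1K .$$
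So the inequality persists, and $E_j/P_j\to0$. By (5.9), $P_{j+1}=P_j-(a+o(1))P_j^2$, whence $jP_j\to1/a$.

Also by (5.9), the direction of $\hat p_j$ changes by $O(E_j)$ at each step, which is summable. Therefore $|\log r_j|\,\hat p_j\to\frac\pi S(e,0)$ for a unit vector $e$. The limit is horizontal because $\nu_\pm(r)\to e_n$. Summing (5.3) from $j$ to $\infty$ gives
$$\nabla f_\pm^{r_j}(0)=\pm\frac{\pi\gamma_\pm^2}{S^2}\,\frac{e+o(1)}{|\log r_j|}.$$
By (4.3), $G_\pm(y)=\nabla f_\pm^{r_j}(0)\cdot y+O(r_jE_j)$ for $|y|\le r_j/4$. Together with (4.1), this is case 2. ∎

**Proof of the estimate in Theorem A.** Let $d=|x-y|$ be small. If $|h(x)|\le d^{1/2}$, apply (5.7), (5.1) and Lemma 2 with $r=d^{1/4}$. They give $|\nabla g_\pm(x)-\nabla g_\pm(y)|\le C/|\log d|$.

If $|h(x)|>d^{1/2}$, we show the stronger bound $Cd/|h(x)|\le Cd^{1/2}$.

* If $h(x)<0$, then $|\nabla u(X)|\ge c|h(x)|$. The bound follows from $|\nabla^2u|\le M$.
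* If $h(x)>0$, then $u_\pm$ is an obstacle solution in the ball of radius $h(x)/2$ about $(x,g_\pm(x))$. After rescaling, it has bounded Hessian and an $\eta$-Lipschitz free boundary through $0$. By compactness and uniqueness for the Cauchy problem, it is close to $U_0(\pm x_n)$ when $\theta_0$ is small. Lemma 3(a) gives $|\nabla^2g_\pm|\le C/h(x)$ in $B'_{h(x)/8}(x)$.

The constants are uniform on $\mathcal F(\eta)$. Sharpness is proved in Section 7. ∎

## 6. Unique continuation

Fix a centre $x$, rescale so that the outer radius is $1$, and write $m(s)=m(x,s)$. Let $1/\delta\ge2$ and $L\ge4$ be integers. Put
$$J=L/\delta,\qquad s_j=\frac{\cosh(j\delta)}{\cosh L},\qquad m_j=m(s_j),\qquad \varepsilon_j=m_j/s_j .$$

**Lemma 7.** There are $\theta_\delta,c_\delta,C_\delta>0$, independent of $L$, with the following property. Suppose $u_{x,s_j}\in\mathcal F(\theta_\delta)$ for $1\le j\le J$. If the integer $N\ge1$ satisfies
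$$e^{2N\delta}\sum_{j=1}^J\varepsilon_j^\sigma\le c_\delta,\tag{6.1}$$
then
$$m(1/8)\le C_\delta\big(e^{-N}+e^{N(L-1)}m_1\big).$$

*Proof.* Restrict all functions to an arbitrary line through the centre, parametrized by arclength $t$ from the centre. Let $H_j=H^{x,s_j}$. Put $\Psi_i=H_{i+1}-H_i$ for $1\le i<J$, and $\Psi_J=-H_J$.

For $i\ge1$ we have $s_{i-1/2}/s_i\le\cosh(\delta/2)/\cosh\delta<1$ and $s_i/s_{i+1}\ge1/2$. So Lemmas 4 and 3(c), with a loss of radius depending only on $\delta$, give:

* $|h-H_j|\le Cm_j\varepsilon_j^\sigma$ on $[-s_{j-1},s_{j-1}]$;
* $\Psi_i$ is holomorphic in $|t|<s_{i-1/2}$, where $|\Psi_i|\le Cm_{i+1}\varepsilon_{i+1}$ for $i<J$ and $|\Psi_J|\le C$.

Expand in the Chebyshev polynomials $T_k(t/s_0)$. Let $\Pi$ be the projection onto degrees $k<N$.

The disc $|t|<s_{i-1/2}$ contains the open ellipse with foci $\pm s_0$ and major semiaxis $s_0\cosh((i-\frac12)\delta)$. By Bernstein's estimate, the $k$-th coefficient of $\Psi_i$ is at most $2e^{-k(i-1/2)\delta}\sup|\Psi_i|$. On the other hand, $|T_k(t/s_0)|\le e^{k(j-1)\delta}$ on $[-s_{j-1},s_{j-1}]$. The coefficients of $H_1$ are $O(m_1)$, because $|H_1|\le Cm_1$ on $[-s_0,s_0]$.

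For $1\le j\le J$, write
$$h=(h-H_j)+\Pi H_1+\sum_{i<j}\Pi\Psi_i-\sum_{i\ge j}(\mathrm{Id}-\Pi)\Psi_i .$$
Sum the geometric series in $k$ and take the supremum over all lines. This gives
$$m_{j-1}\le C\Big(m_j\varepsilon_j^\sigma+Nm_1e^{N(j-1)\delta}+\sum_{i<J}m_{i+1}\varepsilon_{i+1}e^{N(j-i-\frac12)\delta}+e^{N(j-J-\frac12)\delta}\Big).$$
Let $M_*=\max_{0\le j\le J}m_je^{-Nj\delta}$. Since $m_J\le1$, we obtain
$$M_*\le CM_*\,e^{2N\delta}\sum_j\varepsilon_j^\sigma+CNm_1+Ce^{-N(L-1)} .$$
By (6.1), the first term can be absorbed. Finally take $j=(L-2)/\delta$, for which $s_j\ge e^{-2}>1/8$. ∎

**Corollary 8.** For each $K\ge1$ there are $\eta_K,C_K>0$ with the following property. If $u\in\mathcal F(\eta_K)$, $|x|\le1$, $r\le1/4$ and $m(x,r)\le\eta_Kr$, then
$$\frac{m(x,r/8)}r\le C_K\bigg[\Big(\frac{m(x,r/16)}r\Big)^{1/4}+\Big(\frac{m(x,r)}r\Big)^K\bigg].$$

*Proof.* Rescale to $r=1$; we may assume $m(1)>0$. Take $L=4$ and $\delta\le\sigma/(4K)$. Then $s_1<1/16$ and $\sum\varepsilon_j^\sigma\le C_\delta m(1)^\sigma$.

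For small $\eta_K$, Lemma 1 gives the required flatness, and (6.1) holds whenever $N\le K|\log m(1)|$. Let $N$ be the integer part of $\min\big(K|\log m(1)|,\ \frac14|\log m(1/16)|\big)$. ∎

The essential point is that $K$ is arbitrarily large while the exponent $1/4$ stays fixed.

**Proposition 9.** If $h$ vanishes to infinite order at a branch point, then it vanishes in a neighbourhood of that point.

*Proof.* Use adapted coordinates and write $m(s)=m(0,s)$. Suppose $m(s)>0$ for all $s>0$. Then $F(s)=-\log m(s)$ is continuous and nonincreasing, and $|\log s|=o(F(s))$ as $s\to0$.

*Step 1: $F(r/8)/F(r)\to\infty$ as $r\to0$.* Fix $K$ and take $\delta\le\sigma/(16K)$. Rescale a small radius $r$ to $1$. The rescaled function satisfies $m(s)\le s^2$, so $m(s)/s\le m(1)^{1/4}s^{1/2}$. Hence $\sum\varepsilon_j^\sigma\le C_\delta m(1)^{\sigma/4}$, uniformly in $L$.

For small $r$, Lemma 7 therefore applies with $N=\lfloor K|\log m(1)|\rfloor$ and every $L$. Infinite-order vanishing gives $e^{NL}m_1\to0$ as $L\to\infty$. In the original scale we get $m(r/8)\le C_Kr\,(m(r)/r)^K$. Since $K$ is arbitrary, Step 1 follows.

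*Step 2: the ratio stays bounded along a sequence.* Take $K=2\cdot5^{60}$, and rescale so that $u\in\mathcal F(\eta_K)$. Let $0<d\le s$ be small, with $m(s+15d)\le\eta_Kd$. Apply Corollary 8 with $r=16d$ at all centres $|x|\le s-d$. This gives
$$m(s+d)\le C\Big[m(s)^{1/4}+\big(m(s+15d)/d\big)^K\Big].\tag{6.2}$$

For large $k$, choose $R_k$ with $F(R_k)=5^k$, and put $\ell_k=\log(R_k/R_{k+1})>0$. Then $R_k\to0$, so $\sum\ell_k=\infty$.

Suppose $k$ is large and $\ell_k\le1/2$. Take $s=R_{k+1}$ and $d=(e^{\ell_k}-1+2^{-k})s$. Then $d\le s$, $s+d\ge R_k$ and $|\log d|=o(5^k)$. If $s+15d\le R_{k-60}$, then (6.2) applies and gives
$$e^{-5^k}\le C\Big[e^{-\frac54 5^k}+e^{-(2-o(1))5^k}\Big],$$
which is false. Hence $\log(R_{k-60}/s)\le15d/s\le30\ell_k+15\cdot2^{-k}$. For all large $k$, therefore,
$$\ell_k\ge\min\Big(\frac12,\ \frac1{30}\sum_{i=1}^{60}\ell_{k-i}-2^{-k}\Big).$$

Since $\sum\ell_k=\infty$, there is a large $k_0$ with $\ell_{k_0}\ge60\cdot2^{-k_0}$. By induction, $\ell_k\ge2^{-k_0}$ for all $k\ge k_0$. So there is a fixed $q$ with $R_{k+q}\le R_k/8$ for all these $k$. Thus $F(R_k/8)\le5^qF(R_k)$, contradicting Step 1. ∎

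**Proof of Theorem B.** The three cases are mutually exclusive. If $h\equiv0$ near $0$, then $u_\pm$ are flat obstacle solutions by (4.2), and (K4) gives analyticity.

Suppose that neither case 1 nor case 2 holds. By Lemma 6, $m(0,r)\le Cr^b$ for some $b>1$. Choose a noninteger $b'$ with
$$b+\tfrac\sigma2(b-1)<b'<b+\sigma(b-1).$$
By (4.3) and (4.4), in $B'_{r/4}$,
$$|G_\pm-f_\pm^{0,r}|\le Cr^{b'},\qquad |\nabla^j(f_\pm^{0,r}-f_\pm^{0,r/2})|\le C_jr^{b'-j}.$$
Sum over dyadic radii. For $j<b'$, the derivatives $\nabla^jf_\pm^{0,r}(0)$ converge at the rate $r^{b'-j}$. For $j>b'$, we get $|\nabla^jf_\pm^{0,r}|\le Cr^{b'-j}$ in $B'_{r/2}$. Taylor's formula yields polynomials $Q_\pm$ of degree less than $b'$ with
$$G_\pm=Q_\pm+O(|x|^{b'}).$$

If $Q_+=Q_-$, repeat the argument with $b'$ in place of $b$. Each repetition multiplies $b-1$ by at least $1+\sigma/2$. By Proposition 9 the process stops.

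The lowest homogeneous part $Q$ of $Q_+-Q_-$ then has degree $k$ with $2\le k<b'$, and $h=Q+O(|x|^{k+\alpha})$. Since $G_\pm=o(|x|)$, we also get $G_\pm=O(|x|^2)$. By (4.1), $g_\pm=O(|x|^2)$. ∎

## 7. The branch set

Let $u\in\mathcal F(\eta)$ and $Z=\{h=0\}$. By (2.1), the case of Theorem B at a point $x\in Z$ can be read off from the decay of $m(x,r)$ in the given coordinates.

Let $x\in Z$ and $B'_r(x)\subset B'_1$. For an integer $k\ge1$ and $\Lambda\ge1$, say that $(x,r)$ has *type $(k,\Lambda)$* if
$$A:=r^{k-1}|\nabla^kH^{x,r}(x)|>0\qquad\text{and}\qquad \varepsilon(x,r)+r^k\sup_{B'_{r/2}(x)}|\nabla^{k+1}H^{x,r}|\le\Lambda A .$$
Below, constants may depend on $k$ and $\Lambda$. Interpolation and (5.7) give $A\le C\varepsilon(x,r)\le C/|\log r|$.

**Proposition 10.** There are $c,r_*,C>0$ such that the following holds if $(x,r)$ has type $(k,\Lambda)$ and $r\le r_*$. The set $Z\cap B'_{cr}(x)$ is countably $(n-2)$-rectifiable, and
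$$\mathcal H^{n-2}(Z\cap B'_{cr}(x))\le Cr^{n-2}.$$
If $k=1$, this set consists of logarithmic points, and near $x$ it is a $C^1$ hypersurface of $\mathbb R^{n-1}$.

*Proof.* We use induction on $k$. At each stage, first $c$ and then $r_*$ is chosen small.

**The case $k=1$.** For $y\in Z\cap B'_{cr}(x)$, put $r_j=\rho^jr/4$, $H_j=H^{y,r_j}$, $\varepsilon_j=\varepsilon(y,r_j)$ and
$$A_j=|\nabla H_j(y)|,\qquad K_j=r_j\sup_{B'_{r_j/2}(y)}|\nabla^2H_j| .$$
By (4.3) and (4.4),
$$|A_{j+1}-A_j|\le C\varepsilon_j^2,\qquad K_{j+1}\le\rho K_j+C\varepsilon_j^2,\qquad \varepsilon_{j+1}\le C(A_j+K_j+\varepsilon_j^{1+\sigma}).$$
Initially $|\nabla H_0(y)-\nabla H^{x,r}(x)|\le c\Lambda A+CA^2$, $K_0\le\Lambda A_0$ and $\varepsilon_0\le8\Lambda A_0$. All $\varepsilon_j$ are $O(1/|\log r|)$. By induction, $K_j\le\Lambda A_j$ and $\varepsilon_j\le CA_j$ for all $j$. Interpolation then gives $A_j\le C\varepsilon_j$.

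In particular $A_{j+1}\ge A_j-CA_j^2$. So $\varepsilon_j$ is positive and does not decay geometrically. Hence $y$ is a logarithmic point.

Let $N(q)=(-q,1)/\sqrt{1+|q|^2}$. By (5.1), (5.7) and Lemma 2,
$$\hat p(y,r_j)=-DN(\nabla g_+(y))\,\nabla H_j(y)+O(A_j/|\log r_j|).$$
Thus $|\hat p(y,r_j)|\asymp A_j\asymp\varepsilon_j$. By (5.3) and (5.7), the direction of $\hat p(y,r_j)$ changes by $O(|\log r_j|^{-1-\sigma})$ at each step. Hence there is a unit vector $e(y)$ with
$$\nabla H_j(y)/A_j=e(y)+O(|\log r_j|^{-\sigma}).$$
Taking $j=0$ shows that $e(y)$ is as close as we wish to $e_0=\nabla H^{x,r}(x)/A$.

Let $z\ne y$ be another point of $Z\cap B'_{cr}(x)$. Let $\tau$ be small, with $|z-y|\le\tau r/4$. Apply (4.3) and Taylor's formula at a radius $r_j\asymp|z-y|/\tau$. Since $h(y)=h(z)=0$,
$$|e(y)\cdot(z-y)|\le C\big(\tau+\tau^{-1}|\log r_j|^{-\sigma}\big)|z-y| .$$
Fixing $\tau$ small shows that $Z\cap B'_{cr}(x)$ lies in a $1$-Lipschitz graph in the direction $e_0$. This gives the measure bound. Letting first $|z-y|\to0$ and then $\tau\to0$ shows that the set is uniformly differentiable as a graph.

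By (4.3), $h$ changes sign in $B'_{cr}(x)$ on every line parallel to $e_0$ through $B'_{cr/10}(x)$. So near $x$ the set $Z$ is a full graph, and it is $C^1$.

**The case $k\ge2$.** Rescale to $r=1$, remembering that $A$ is small. Let $H=H^{x,1}$, and let $Q$ be its homogeneous Taylor term of degree $k$ at $x$. Choose a unit vector $e$ with $|Q(e)|\ge c_1A$. Let $\mathrm{pr}$ be the orthogonal projection of $\mathbb R^{n-1}$ onto $e^\perp$.

For $y\in Z\cap B'_c(x)$ and dyadic $s\le1/4$, put
$$b(y,s)=\max_{1\le j<k}s^{j-k}|\nabla^jH^{y,s}(y)| .$$
Let $s_y$ be the largest such $s$ with $b(y,s)\ge A$, or $0$ if there is none. For dyadic $s\in[s_y,1/4]$ we claim
$$\varepsilon(y,s)\le CAs^{k-1},\qquad |\nabla^k(H^{y,s}-H)|\le CA^2\ \text{ in }B'_{s/2}(y),\tag{7.1}$$
$$b(y,s)\le C(As_y/s+A^2).\tag{7.2}$$

We prove (7.1) by descending induction on $s$. Suppose the first bound holds with a constant $C_1$ down to some $s>s_y$. Summing (4.4) gives the second bound at the radii $s$ and $s/2$. In particular $|\nabla^kH^{y,s}|\le CA$, with $C$ independent of $C_1$ when $A$ is small. Since $b(y,s)<A$ and $h(y)=0$, Taylor's formula and (4.3) give
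$$m(y,s/2)\le CAs^k+C(C_1A)^{1+\sigma}s^k .$$
This closes the induction for $C_1$ large and $A$ small.

For (7.2), note that $b(y,s_y)\le CA$ by interpolation if $s_y>0$. If $s_y=0$, then $\nabla^jH^{y,s}(y)\to0$ for $1\le j<k$. In both cases, summing (4.4) from $s_y$ to $s$ gives (7.2).

Next let $y,z\in Z\cap B'_c(x)$ and $d=|y-z|$. We claim
$$s_y\le C(d+s_z),\qquad d\le C\big(|\mathrm{pr}(y-z)|+s_z\big).\tag{7.3}$$

For the first inequality, suppose $s=s_y>8(d+s_z)$. Compare $H^{y,s}$ with $H^{z,s/2}$ by (4.4), and use (7.1) and (7.2) at $z$. This gives
$$A\le b(y,s)\le CA(d+s_z)/s+CA^2 ,$$
and the inequality follows.

For the second, we may assume that $s_z/d$ is small. Expand $H^{z,s}$ at $z$ for the dyadic $s\in(2d,4d]$. Since $h(y)=h(z)=0$, estimates (4.3), (7.1) and (7.2) give
$$|Q(y-z)|\le CAd^k\big(s_z/d+c+A^\sigma\big)\le\tfrac12c_1Ad^k .$$
So $(y-z)/d$ stays a definite distance from $\pm e$. This proves (7.3).

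By (7.3), the set $\{s_y=0\}$ lies in a Lipschitz graph over $e^\perp$ and has measure at most $C$.

If $s_y>0$, then (7.1) and interpolation show that $(y,s_y)$ has type $(j,\Lambda')$ for some $j<k$, with $\Lambda'=\Lambda'(k,\Lambda)$. By the induction hypothesis, there is $c'>0$ such that $Z\cap B'_{c's_y}(y)$ is rectifiable with measure at most $Cs_y^{n-2}$. By Vitali's lemma, choose disjoint balls $B'_{c's_y/5}(y)$, $y\in\mathcal Y$, whose fivefold dilates cover $\{s_y>0\}$.

For a small fixed $\tau$, consider the balls in $e^\perp$ with centres $\mathrm{pr}\,y$ and radii $\tau s_y$, for $y\in\mathcal Y$. If two of them meet, then (7.3) gives $s_y\asymp s_z$ and $|y-z|\le Cs_y$. By disjointness of the Vitali balls, the projected balls have bounded overlap. Hence $\sum_{\mathcal Y}s_y^{n-2}\le C$. This completes the induction. ∎

**Proof of Theorem C.** Case 1 is an open condition, so $\mathcal B^*$ is closed in $\Omega$.

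Take a point of $\mathcal B^*$ with adapted coordinates. In case 2, the proof of Lemma 6 shows that $(0,r_j)$ has type $(1,\Lambda)$ for a fixed $\Lambda$ and all large $j$. In case 3, use the estimates in the proof of Theorem B with $b=k$. Along dyadic radii they give
$$\nabla^kH^{0,r}(0)\to\nabla^kQ\ne0,\qquad r\sup_{B'_{r/2}}|\nabla^{k+1}H^{0,r}|\to0 .$$
So $(0,r)$ has type $(k,\Lambda)$ for a fixed $\Lambda$ and all small dyadic $r$.

Now apply Proposition 10 and lift by the $C^1$ function $g_+$. This gives the measure bound, the rectifiability, and the statement about logarithmic points.

It remains to show that $\mathcal B^*$ is open in $\mathcal B$. Suppose that the interior of $Z$ in $B'_1$ is neither empty nor all of $B'_1$. Then some ball contained in this interior has a boundary point $y\in B'_1$ outside it. The lifted point belongs to $\mathcal B^*$, and the tangent directions of $\mathcal B$ there fill at least half of the tangent hyperplane. By Theorem B, these directions lie in the zero set of a nonzero polynomial. This is a contradiction. So near a point of $\mathcal B^*$ there are no points in case 1. ∎

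**Sharpness in Theorem A.** Let $a>0$ be small and $\nu_a=(e_n-ae_1)/\sqrt{1+a^2}$. Let $u$ be the solution in $B_4$ with boundary values
$$u^a(X)=\lambda_+U_0(\nu_a\cdot X)-\lambda_-U_0(-x_n).$$
By comparison, both $u$ and $u^a$ lie between $U(x_n-Ca)$ and $U(x_n+Ca)$. Thus $u-u^a$ is $O(a^2)$ in the slab $|x_n|\le Ca$ and harmonic outside it. Hence $|u-u^a|\le Ca^2$ in $B_4$.

By (K1) and (K2), after a vertical translation and a fixed rescaling, $u\in\mathcal F(\eta)$ for all small $a$. Interpolation in the slab gives $|h|\le Ca$. By Lemmas 4 and 3(a), for each fixed small $r$,
$$H^{x,r}(y)=ay_1+O(a^2)\ \text{ in }C^2(B'_{r/2}(x)),\qquad h(y)=ay_1+O(a^{1+\sigma})\ \text{ in }B'_1 .$$
Take $r=r_*$ from Proposition 10 with $(k,\Lambda)=(1,2)$. For small $a$, the function $h$ has a zero $x$ near $0$, and $(x,r)$ has type $(1,2)$. So $x$ is a logarithmic point.

In coordinates adapted to this point,
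$$g_\pm(te)\sim\pm\frac{\pi\gamma_\pm^2}{S^2}\,\frac t{|\log t|}\qquad(t\downarrow0).$$
Hence neither $\nabla g_+$ nor $\nabla g_-$ has modulus $o(1/|\log t|)$. The same example shows that the dimension $n-2$ in Theorem C is attained. ∎

## References

* [ADN] S. Agmon, A. Douglis, L. Nirenberg, *Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I*, Comm. Pure Appl. Math. 12 (1959).
* [ASW] J. Andersson, H. Shahgholian, G. S. Weiss, *Uniform regularity close to cross singularities in an unstable free boundary problem*, Comm. Math. Phys. 296 (2010).
* [A] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
* [C] L. Caffarelli, *The obstacle problem revisited*, J. Fourier Anal. Appl. 4 (1998).
* [FSV1] L. Ferreri, L. Spolaor, B. Velichkov, *On the boundary branching set of the one-phase problem*, arXiv:2407.15230.
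* [FSV2] L. Ferreri, L. Spolaor, B. Velichkov, *Fine structure of the two-phase Bernoulli free boundaries in 2D*, arXiv:2604.23843.
* [KN] D. Kinderlehrer, L. Nirenberg, *Regularity in free boundary problems*, Ann. Scuola Norm. Sup. Pisa (4) 4 (1977).
* [PSU] A. Petrosyan, H. Shahgholian, N. Uraltseva, *Regularity of Free Boundaries in Obstacle-Type Problems*, AMS, 2012.
* [SY] O. Savin, H. Yu, *Free boundary regularity in the triple membrane problem*, Ars Inveniendi Analytica (2021), Paper No. 3.
* [SUW] H. Shahgholian, N. Uraltseva, G. S. Weiss, *The two-phase membrane problem – regularity of the free boundaries in higher dimensions*, Int. Math. Res. Not. (2007).
* [SW] H. Shahgholian, G. S. Weiss, *The two-phase membrane problem – an intersection-comparison approach to the regularity at branch points*, arXiv:math/0502015.
* [SZ] J. Sjöstrand, M. Zworski, *Complex scaling and the distribution of scattering poles*, J. Amer. Math. Soc. 4 (1991).
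* [U] N. Uraltseva, *Two-phase obstacle problem*, J. Math. Sci. 106 (2001).
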